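\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title[Uniform finiteness]{Uniform finiteness of $p$-adic \'etale cohomology for rigid-analytic varieties}
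\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On a proper rigid-analytic variety of dimension $d$ over a complete algebraically closed extension of $\Q_p$, we show that the cohomology of an $\F_p$-local system of rank $r$ has dimension $O(r(\log r)^d)$. Nothing is assumed about singularities, reduction or ramification. The bound is optimal up to the logarithm, which can be dropped if the Sylow $p$-subgroup of the monodromy group has bounded Frattini length.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks how large the mod $p$ \'etale cohomology of a proper rigid-analytic variety can be as the coefficients vary. Throughout, $K$ is a complete algebraically closed extension of $\Q_p$ with ring of integers $\OO$, and $\F$ denotes a finite field of characteristic $p$.

Scholze's $p$-adic Hodge theory for rigid-analytic varieties rests on his finiteness theorem, \cite[Theorem 1.1]{Scholze}: if $X/K$ is proper and smooth, then every $\F_p$-local system $\LL$ on $X$ has finite-dimensional cohomology. The theorem gives no estimate for the dimension. If $X$ is algebraic, one gets an estimate by passing to the complex numbers and choosing a triangulation: the Betti numbers of $\LL$ are at most a constant times its rank. For general $X$ there is no such comparison. Our main result is that nearly the same estimate holds.

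\begin{thm}\label{ThmA} Let $X$ be a proper rigid-analytic variety of dimension $d$ over $K$. There is a constant $c$, depending only on $X$, such that for every $\F$ and every $\F$-local system $\LL$ of rank $r\geq 1$ on $X_\et$,
\[
\sum_i \dim_\F H^i(X_\et,\LL)\leq c\, r\,(1+\log r)^d\ .
\]
\end{thm}

The factor $r$ is needed: on a curve of genus $g\geq 2$, one has $\dim H^1\geq (2g-2)r$. The logarithm comes from the $p$-part of the monodromy. For a finite group $G$, let $\ell(G)$ be the Frattini length of a Sylow $p$-subgroup $P$. This is the least $\ell$ for which there is a subnormal series $P=P_0\supset\ldots\supset P_\ell=1$ with elementary abelian quotients. For $G=\GL_r(\F)$ one has $\ell(G)\leq\lceil\log_2 r\rceil$, so Theorem \ref{ThmA} is a special case of the next result.

\begin{thm}\label{ThmB} Let $X$ be as in Theorem \ref{ThmA}. There is a constant $c$, depending only on $X$, with the following property. Let $Y\to X$ be a torsor under a finite group $G$, let $\Lambda$ be an $\F[G]$-module of dimension $r$, and let $\LL$ be the associated local system. Then
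\[
\sum_i \dim_\F H^i(X_\et,\LL)\leq c\, r\,(1+\ell(G))^d\ .
\]
\end{thm}

Thus the optimal, linear, bound holds on any class of local systems for which $\ell(G)$ is bounded. An example is the class of all subquotients of tensor products, with any number of factors, of local systems of rank at most $m$.

\begin{rem} One would like to have the bound $cr$ for all local systems. We neither prove nor disprove this. Remark \ref{Obstacle} indicates why we expect that it would require an argument of a different kind.
\end{rem}

Through the comparison theorems, one obtains bounds in coherent cohomology.

\begin{cor}\label{CorC} In each of the following statements, $c$ depends only on $X$, and $d=\dim X$.
\begin{enumerate}
\item Let $X/K$ be proper, and let $\LL$ be a torsion-free lisse $\Z_p$-sheaf of rank $r\geq 1$. Then $\bigoplus_i H^i(X_\et,\LL)$ is generated over $\Z_p$ by at most $cr(1+\log r)^d$ elements.
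\item Let $X$ be proper and smooth over a complete discretely valued extension $k$ of $\Q_p$ with perfect residue field. If $\mathcal{E}$ is the filtered module with integrable connection associated with a de Rham lisse $\Z_p$-sheaf of rank $r\geq 1$, then
\[
\sum_{i,j}\dim_k H^{i,j}_{\mathrm{Hodge}}(X,\mathcal{E})\leq c\,r\,(1+\log r)^d\ .
\]
\item Let $X/K$ be proper and smooth. If $Y\to X$ is finite \'etale of degree $r\geq 1$, then
\[
\sum_{i,j}\dim_K H^i(Y,\Omega^j_Y)\leq\sum_i\dim_{\F_p}H^i(Y_\et,\F_p)\leq c\,r\,(1+\log r)^d\ .
\]
\end{enumerate}
\end{cor}

There is also a substitute for the cellular cochain complex of a Galois cover.

\begin{cor}\label{CorD} In the situation of Theorem \ref{ThmB}, $R\Gamma(Y_\et,\F_p)$ is represented by a complex of projective $\F_p[G]$-modules in degrees $0,\ldots,2d$, each generated by at most $\lceil c(1+\ell(G))^d\rceil$ elements.
\end{cor}

We now describe the proof. Its outer layer is that of \cite[\S 5]{Scholze}, which goes back to Kiehl, \cite{Kiehl}. One replaces $\LL$ by $\LL\otimes\OO_X^+/p$, and studies the restriction from an affinoid $V$ with toric coordinates to a relatively compact rational subset $V'$. Scholze shows that the image of the restriction map on cohomology is almost finitely generated. We have to count generators. The difficulty is that no fixed covering of $X$ trivializes all local systems.

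The count has two steps. In the first, we show that the normalized traces in the toric tower over $Y|_V$ are nearly integral from a level $n=2\ell(G)+O(1)$ on. The reason is that on a general residue class the monodromy is a $p$-group, so that $Y$ splits on polydiscs of radius $|p|^{2\ell(G)+O(1)}$. The trace can then be computed from a Taylor series. This step alone leads to the bound $O(rp^{nd})$, which is exponential in $\ell(G)$.

The second step replaces $p^n$ by $n$. The cohomology is computed by a module $M$ with an action of $\Gamma=\Z_p^d$. Multiplication by monomials identifies $M$ with each of its twists by a character of $\Gamma/p^n\Gamma$. We choose about $(p^n/n)^d$ characters that lie far enough apart for Lagrange interpolation to have small denominators. A single Koszul complex, of the same size as before, then accounts for the cohomology of all these twists at once. So we may divide the first bound by the number of twists.

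The finiteness theorem has been extended to singular spaces by Scholze, \cite{Survey}, and to Zariski-constructible sheaves by Bhatt and Hansen, \cite{BH}. Versions for $\Q_p$-local systems are due, among others, to Kedlaya and Liu, \cite{KL}, and to Li, Nizio\l, Reinecke and Zavyalov, \cite{LNRZ}. These results treat one sheaf at a time. For general $X$, we have not found in the literature any bound on mod $p$ Betti numbers in terms of $X$ and the rank alone. In degree $1$, a linear bound would follow from finite generation of $\pi_1(X)$, which is expected; Achinger, H\"ubner, Lara and Stix prove it for the tame quotient, \cite{AHLS}. For schemes in positive characteristic and coefficients prime to the characteristic, Hu and Teyssier bound Betti numbers in terms of rank and wild ramification, \cite{HT}. Among our tools, the splitting of \'etale covers on discs of controlled radius goes back to Dwork and Robba, \cite{DR}, and L\"utkebohmert, \cite{Lut}. Normalized traces are due to Tate, \cite{Tate}, and the decomposition of the toric tower into characters to Faltings, \cite{Faltings}.

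Section \ref{SecRank} sets up the counting of generators. Sections \ref{SecTower} and \ref{SecLocal} contain the two steps just described. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{SecGlobal}, and the corollaries in Section \ref{SecAppl}. The main results that we quote are stated in Section \ref{SecMisc}.

\section{Ranks of $\OO$-modules}\label{SecRank}

We normalize the valuation of $K$ by $v(p)=1$. For rational $\delta\geq 0$, we write $p^\delta$ for an element of valuation $\delta$. All exponents $\delta$, $\epsilon$ below are rational.

\begin{definition} Let $M$ be a module over a valuation ring. Its rank $\rk M\leq\infty$ is the supremum, over all finitely generated submodules $N\subset M$, of the minimal number of generators of $N$. For a map $u:M\to M'$ of $\OO$-modules, we set
\[
\rk_\delta(u)=\rk\big(p^\delta u(M)\big)\ .
\]
\end{definition}

This notion of rank counts torsion: for example, $p^\delta(\OO/p)^h$ has rank $h$ if $\delta<1$.

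\begin{lem}\label{Rank} Consider modules over a valuation ring.
\begin{enumerate}
\item Any subquotient of $M$ has rank at most $\rk M$.
\item If $0\to M'\to M\to M''\to 0$ is exact, then $\rk M\leq\rk M'+\rk M''$, with equality if the sequence splits.
\item A module generated by $k$ elements has rank at most $k$.
\end{enumerate}
\end{lem}

\begin{proof} Part (i) holds because finitely generated submodules of a quotient can be lifted. For (ii), let $N\subset M$ be finitely generated, and choose at most $\rk M''$ elements of $N$ that generate its image in $M''$. Subtracting combinations of these from the generators of $N$, we write $N$ as the sum of their span and a finitely generated submodule of $M'$. This gives the inequality. Equality in the split case follows from Nakayama's lemma. Finally, the ring itself has rank $1$, as its finitely generated ideals are principal. So (iii) follows from (i) and (ii).
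\end{proof}

It follows that $\rk_\delta$ is additive in finite direct sums of maps, and that $\rk_\delta(p^\epsilon u)=\rk_{\delta+\epsilon}(u)\leq\rk_\delta(u)$. Moreover, $\rk_\delta(u)$ does not increase if $u$ is composed on either side with another map, or is replaced by a map that it induces on subquotients. We use these facts freely.

\begin{lem}\label{Kernel} If the kernel of $u:M\to M'$ is killed by $p^\epsilon$, then $\rk(p^{\delta+\epsilon}M)\leq\rk_\delta(u)$.
\end{lem}

\begin{proof} The rule $u(p^\delta m)\mapsto p^\epsilon p^\delta m$ is a well-defined surjection $p^\delta u(M)\to p^{\delta+\epsilon}M$.
\end{proof}

The next lemma is a quantitative form of \cite[Lemma 5.4]{Scholze}.

\begin{lem}\label{Filtered} Let $M_0,\ldots,M_s$ be $\OO$-modules with filtrations $M_j=F^0M_j\supset\ldots\supset F^sM_j=0$, and let $u_j:M_j\to M_{j+1}$ be filtered maps. Then
\[
\rk_{s\delta}(u_{s-1}\cdots u_0)\leq\sum_{j=0}^{s-1}\rk_\delta(\mathrm{gr}^j u_j)\ .
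\]
\end{lem}

\begin{proof} Put $k_j=\rk_\delta(\mathrm{gr}^ju_j)$, and let $N\subset M_0$ be finitely generated. We claim that
\[
p^{j\delta}u_{j-1}\cdots u_0(N)=N_j'+N_j''\ ,
\]
where $N_j'$ has at most $k_0+\ldots+k_{j-1}$ generators and $N_j''\subset F^jM_j$ is finitely generated. This is clear for $j=0$. If it holds for $j$, then the image of $p^\delta u_j(N_j'')$ in $\mathrm{gr}^jM_{j+1}$ has at most $k_j$ generators. As in the proof of Lemma \ref{Rank} (ii), $p^\delta u_j(N_j'')$ is then the sum of a module with at most $k_j$ generators and a finitely generated submodule of $F^{j+1}M_{j+1}$. This proves the claim for $j+1$. The case $j=s$ gives the lemma.
\end{proof}

\section{Finite \'etale covers in the toric tower}\label{SecTower}

Let $\T^d$ be the affinoid torus with algebra $K\langle T_1^{\pm1},\ldots,T_d^{\pm1}\rangle$.

\begin{definition} A chart is an affinoid $V=\Spa(A,A^\circ)$ over $K$, together with a map $T:V\to\T^d$ that is a composite of rational embeddings and finite \'etale maps.
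\end{definition}

Fix a chart $V$. For a torsor $Y=\Spa(B,B^\circ)\to V$ under a finite group $G$, let $Y_n=\Spa(B_n,B_n^\circ)$ be the pullback of $Y$ along the $p^n$-th power map of $\T^d$. Thus
\[
B_n=\bigoplus_{b\in(p^{-n}\Z\cap[0,1))^d}T^bB\ .
\]
Define $A_n$ in the same way. These algebras are reduced, and we give them their supremum norms. We put $B_\infty=\bigcup B_n$ and $B_\infty^\circ=\bigcup B_n^\circ$, without completing. After a choice of compatible roots of unity $\zeta_{p^n}$, the group $\Gamma=\Z_p^d$ acts on $B_\infty$: the basis vector $\gamma_j$ multiplies $T_j^{1/p^n}$ by $\zeta_{p^n}$, and fixes $B$ and the roots of the other coordinates. This action commutes with that of $G$.

For rational $\rho>0$, let $D(\rho)\subset\T^d$ be the closed polydisc given by $v(z_j-1)\geq\rho$ for all $j$.

\begin{lem}\label{Discs} There is an integer $N_0\geq1$, depending only on the chart, such that for every $x\in V(K)$ there is a map $\iota_x:D(N_0)\to V$ with the following properties.
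\begin{enumerate}
\item We have $\iota_x(1)=x$ and $T(\iota_x(z))=T(x)z$.
\item For every $h\in A^\circ$, the function $\iota_x^\ast h-h(x)$ has norm at most $|p|$.
\end{enumerate}
\end{lem}

\begin{proof} Write $A=K\langle T^{\pm1},Z_1,\ldots,Z_s\rangle/I$. As $T$ is \'etale, $I/I^2\to\bigoplus A\,dZ_j$ is an isomorphism. So for some integer $a\geq0$ there are $f_1,\ldots,f_s\in I$, with coefficients in $\OO$, whose Jacobian matrix with respect to $Z$ is $p^a$ times the identity modulo $I$. They generate $I/I^2$, so $V$ is open and closed in their zero locus. For $z\in D(2a+2)$ and $w$ in the $s$-dimensional unit polydisc, Taylor expansion gives
\[
f\big(T(x)z,\,Z(x)+p^{a+1}w\big)=p^{2a+1}\big(w+p\,g(z,w)\big)\ ,
\]
where $g$ has norm at most $1$. By Hensel's lemma, the right-hand side has a unique zero $w=w(z)$ of norm at most $1$, and $w(1)=0$. Since $D(2a+2)$ is connected, this defines a map $D(2a+2)\to V$ satisfying (i). Its restriction to $D(2a+3)$ also satisfies (ii).
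\end{proof}

Let $\tilde A=A^\circ/A^{\circ\circ}$ be the reduction of $A$, and set
\[
N=N_0+2\ell(G)\ .
\]

\begin{prop}\label{Splitting} There is a dense open subset $\Omega\subset\Spec\tilde A$ such that, for every $x\in V(K)$ specializing into $\Omega$, the torsor $\iota_x^\ast Y$ is trivial over $D(N)$.
\end{prop}

The subset $\Omega$ depends on $Y$, but the radius depends only on $V$ and $\ell(G)$.

\begin{proof} Let $P\subset G$ be a Sylow $p$-subgroup, and let $C=B^P$. This is a finite \'etale $A$-algebra of degree prime to $p$. We first find $\Omega$ such that $Y/P$ has a section over $\iota_x$.

Let $\eta$ be a Shilov point of $V$, with completed residue field $E$, cf. Proposition \ref{Shilov}. Write $C\otimes_AE=\prod E_j$ as a product of fields. Some factor, say $E_1$, has degree prime to $p$ over $E$, and therefore has no defect. As the value group of $E$ is divisible, the residue extension has degree $[E_1:E]$; in particular, it is separable. Lift a nonzero primitive element of the residue extension to $g_1\in E_1^\circ$, and put $g=(g_1,0,\ldots,0)$. The characteristic polynomial of $g$ has coefficients in $E^\circ$, and its reduction has a simple root in an algebraic closure.

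These two properties survive a small perturbation of $g$, and also multiplication by an element of $E$ of absolute value $1$. The fractions $f/a$ with $f\in C$, $a\in A$ and $|a(\eta)|=1$ are dense in $C\otimes_AE$. So some $f\in C$ has both properties. Choose $h\in A^\circ$ of absolute value $1$ at $\eta$ and of absolute value less than $1$ at the other Shilov points. After multiplying $f$ by a high power of $h$, its characteristic polynomial $\chi$ lies in $A^\circ[S]$. The points of $\Spec\tilde A$ over which $\tilde\chi$ has a simple geometric root form the image of the \'etale map
\[
\Spec\big(\tilde A[S]/\tilde\chi\big)[1/\tilde\chi']\to\Spec\tilde A\ .
\]
This image is open, and contains the generic point corresponding to $\eta$. Let $\Omega$ be the union of these open subsets over all $\eta$.

Assume that $x$ specializes into the open subset attached to $f$. Then $\chi_x\in\OO[S]$ has a root at which its derivative is a unit, and $\iota_x^\ast\chi\equiv\chi_x$ modulo $p$ by Lemma \ref{Discs} (ii). Hensel's lemma gives a factorization $\iota_x^\ast\chi=(S-\alpha)\psi$ into comaximal factors over $D(N_0)$. By the Cayley--Hamilton theorem, $\iota_x^\ast C$ decomposes accordingly, and the factor belonging to $S-\alpha$ has degree $1$. So $\iota_x^\ast(Y/P)$ has a section, and $\iota_x^\ast Y$ is induced from a $P$-torsor.

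Next, any $\Z/p$-torsor on $D(\rho)$ becomes trivial on $D(\rho+2)$. Indeed, the polydisc has trivial Picard group, so the torsor is obtained by extracting a $p$-th root of a unit. We can take this unit to be $1+h$, where $h(1)=0$ and $\|h\|<1$. On $D(\rho+2)$ we have $\|h\|<|p|^2\leq|p|^{p/(p-1)}$, so the binomial series for $(1+h)^{1/p}$ converges. The same triviality statement follows for torsors under elementary abelian $p$-groups. Hence, for a series $(P_j)$ as in the definition of $\ell(G)$, a $P_j$-torsor on $D(\rho)$ reduces to a $P_{j+1}$-torsor on $D(\rho+2)$. Applying this $\ell(G)$ times proves the proposition.
\end{proof}

For $m\geq n$, let $\tau_{m,n}:B_m\to B_n$ be the trace divided by the degree $p^{(m-n)d}$.

\begin{prop}\label{Trace} Let $m\geq n\geq N$, and put $\epsilon_n=dp^{N-n}$. Then $p^{\epsilon_n}\tau_{m,n}(B_m^\circ)\subset B_n^\circ$.
\end{prop}

\begin{proof} Let $m>N$ and $\rho=p^{N-m}$. We will show that
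\begin{equation}\label{OneStep}
p^{d(p-1)\rho}\,\tau_{m,m-1}(B_m^\circ)\subset B_{m-1}^\circ\ .
\end{equation}
This suffices, as $\sum_{m>n}d(p-1)p^{N-m}=\epsilon_n$.

Call $x\in V(K)$ general if it specializes into $\Omega$. Every element of $A$ attains its norm at a general point, because $\Omega$ is dense. If $g\in B_{m-1}$ has characteristic polynomial $S^k+a_1S^{k-1}+\ldots+a_k$ over $A$, then the maximum of $|g|$ on the fibre over $x$ is $\max_j|a_j(x)|^{1/j}$. So $g$ attains its norm over a general point, and it is enough to check \eqref{OneStep} over such points.

A point of $Y_m(K)$ over a general $x$ is a pair $(y,t)$, where $y\in Y(K)$ lies over $x$ and $t^{p^m}=T(x)$. By Proposition \ref{Splitting}, $\iota_x$ lifts to a map $s:D(N)\to Y$ with $s(1)=y$. The inequality
\[
v(z^p-1)\geq\min\big(p\,v(z-1),\,v(z-1)+1\big)
\]
shows that the $p^{m-N}$-th power map sends $D(\rho)$ into $D(1)$, and that the $p^m$-th power map sends it into $D(N)$. We get a map
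\[
o:D(\rho)\to Y_m\ ,\qquad o(z)=\big(s(z^{p^m}),\,tz\big)\ .
\]
Since $\rho<1/(p-1)$, the group $\mu_p^d$ lies in $D(\rho)$. The map $o$ sends it bijectively onto the fibre of $Y_m\to Y_{m-1}$ through $(y,t)$.

Let $f\in B_m^\circ$, and write $o^\ast f=\sum_Ic_I(z-1)^I$, so that $v(c_I)\geq-\rho|I|$. The value of $\tau_{m,m-1}(f)$ at the image of $(y,t)$ is
\[
\sum_{I=(i_1,\ldots,i_d)}c_I\,\alpha_{i_1}\cdots\alpha_{i_d}\ ,\qquad\text{where}\quad\alpha_k=\frac1p\sum_{\zeta\in\mu_p}(\zeta-1)^k\ .
\]
Each $\alpha_k$ is an integer, by the binomial formula. Therefore
\[
v(\alpha_k)\geq\max\Big(0,\frac k{p-1}-1\Big)\geq\rho\big(k-(p-1)\big)\ .
\]
So every term of the sum has valuation at least $-d(p-1)\rho$, which proves \eqref{OneStep}.
\end{proof}

\begin{cor}\label{Decomposition} Let $n\geq N$ and $J_n=(\Z[\frac1p]\cap[0,p^{-n}))^d$. Then
\[
p^{\epsilon_n}B_\infty^\circ\subset\bigoplus_{b\in J_n}T^bB_n^\circ\subset B_\infty^\circ\ .
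\]
\end{cor}

\begin{proof} The coefficient of $T^b$ in $f\in B_m$ is $\tau_{m,n}(T^{-b}f)$, and $T^b$ is a unit of $B_\infty^\circ$.
\end{proof}

\section{The local estimate}\label{SecLocal}

For each $\F$ we fix a ring homomorphism $\F\to\OO/p$. Tensor products with $\F$-modules are taken over $\F$, unless indicated otherwise. For a rational subset $V'$ of a chart $V$, we write $V'\Subset V$ if the restriction map on functions is completely continuous. In this section we prove the following theorem.

\begin{thm}\label{Local} Let $V$ be a chart of dimension $d\geq1$, let $V'\Subset V$, and let $\delta>0$. There is a constant $c=c(V,V',\delta)$ with the following property. Let $Y\to V$ be a torsor under a finite group $G$, let $\Lambda$ be an $\F[G]$-module of dimension $r$, and let $\LL$ be the associated local system. Then for all $i$,
\[
\rk_\delta\Big(H^i(V_\et,\LL\otimes\OO_V^+/p)\to H^i(V'_\et,\LL\otimes\OO_V^+/p)\Big)\leq c\,r\,(1+\ell(G))^d\ .
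\]
\end{thm}

Choose $0<\epsilon<1$ with $(d+5)\epsilon\leq\delta$. Choose an integer $e\geq1$ such that $dp^{-e}\leq\epsilon$, and such that $p^k\geq k/\epsilon$ for all $k\geq e$. These choices do not involve $Y$ or $\Lambda$. For the rest of the section, we set
\[
n=N+e=N_0+2\ell(G)+e\ ,
\]
so that $\epsilon_n\leq\epsilon$. We use primes for the objects obtained by restriction to $V'$, and put
\[
M=(\Lambda\otimes B_\infty^\circ/p)^G\ ,\qquad M_n=(\Lambda\otimes B_n^\circ/p)^G\ ,\qquad M'=(\Lambda\otimes B_\infty^{\prime\circ}/p)^G\ .
\]

We start by counting functions at level $n$.

\begin{lem}\label{Functions} There is a constant $c_0$, depending only on $V$, $V'$ and $e$, such that $\rk_\epsilon(A_n^\circ\to A_n^{\prime\circ}/p)\leq c_0p^{nd}$.
\end{lem}

\begin{proof} Let $n_0=N_0+e$. The map $A_{n_0}\to A'_{n_0}$ is a finite direct sum of copies of $A\to A'$, so it is completely continuous. Write it as the sum of an operator whose image has finite dimension $c_0$ and an operator of norm at most $|p|$. Then the image of $A_{n_0}^\circ$ in $A_{n_0}^{\prime\circ}/p$ is a subquotient of the $\OO$-module $K^{c_0}$, so its rank is at most $c_0$. By Corollary \ref{Decomposition}, applied to the trivial group at level $n_0$, the module $p^\epsilon A_n^\circ$ lies in a sum of at most $p^{nd}$ modules $T^bA_{n_0}^\circ\subset A_n^\circ$. The lemma follows.
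\end{proof}

The next lemma is where the rank of $\LL$ enters, and it enters linearly.

\begin{lem}\label{Sections} We have $\rk_{3\epsilon}(M_n\to M')\leq c_0\,r\,p^{nd}$.
\end{lem}

\begin{proof} For $\lambda$ in the dual $\Lambda^\vee$ and $y\in B_\infty^\circ$, put
\[
\psi_{\lambda,y}=\sum_{g\in G}g\lambda\otimes gy\in\Lambda^\vee\otimes B_\infty^\circ/p\ .
\]
Let $\Psi$ be the $\OO$-span of the $\psi_{\lambda,y}$ with $y\in B_n^\circ$. For $w\in M_n$, the pairing $\langle\psi_{\lambda,y},w\rangle$ equals $\sum_gg(y\lambda(w))$. Hence
\begin{equation}\label{Pairing}
\langle\Psi,M_n\rangle\subset A_n^\circ/p\ .
\end{equation}
Choose $x_a,y_a\in B_\infty^\circ$ as in Proposition \ref{Perfectoid} (ii). Then $\sum_ax_a\psi_{\lambda,y_a}=\lambda\otimes p^\epsilon$. By Corollary \ref{Decomposition}, we can write $p^\epsilon y_a=\sum_bT^by_{a,b}$ with $y_{a,b}\in B_n^\circ$. As $G$ fixes $T^b$, we conclude that there are finitely many elements $\psi_1,\ldots,\psi_s\in\Psi$ whose span over $B_\infty^\circ$ contains $\Lambda^\vee\otimes p^{2\epsilon}$.

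We have no control of $s$, so we reduce the number of these elements to $r$. The norm of $B'_n$ is the maximum of the absolute values at its finitely many Shilov points. Extend each of these points to a homomorphism $\xi:B'_\infty\to K_\xi$, where $K_\xi$ is an algebraically closed valued extension of $K$, with valuation ring $\OO_\xi$. Then the map $B_n^{\prime\circ}/p\to\prod_\xi\OO_\xi/p$ is injective.

Let $E_\xi\subset\Lambda^\vee\otimes\OO_\xi/p$ be the $\OO_\xi$-span of the images of $\psi_1,\ldots,\psi_s$. It contains $\Lambda^\vee\otimes p^{2\epsilon}$, and by Lemma \ref{Rank} it has at most $r$ generators. By Nakayama's lemma, elements
\[
\phi_j=\sum_{k=1}^sa_{jk}\psi_k\ ,\qquad j=1,\ldots,r\ ,\quad a_{jk}\in\OO\ ,
\]
generate $E_\xi$ as soon as a certain nonzero polynomial over the residue field of $\OO_\xi$ does not vanish at the reductions of the $a_{jk}$. The residue field of $\OO$ is infinite, so we can arrange this for all $\xi$ at once. Then the kernel of
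\[
\phi:\Lambda\otimes B_n^{\prime\circ}/p\to(B_n^{\prime\circ}/p)^r\ ,\qquad w\mapsto\big(\langle\phi_j,w\rangle\big)_j\ ,
\]
is killed by $p^{2\epsilon}$, as one checks at each $\xi$.

Let $I$ be the image of $M_n$ in $\Lambda\otimes B_n^{\prime\circ}/p$. By \eqref{Pairing}, $\phi(I)$ lies in the image of $(A_n^\circ)^r$. Lemma \ref{Functions} gives $\rk_\epsilon(\phi|_I)\leq c_0rp^{nd}$, and Lemma \ref{Kernel} gives $\rk(p^{3\epsilon}I)\leq c_0rp^{nd}$.
\end{proof}

Now we choose the characters.

\begin{lem}\label{Characters} There is a subset $\Sigma\subset\mu_{p^n}$ with at least $\epsilon p^{n-1}/n$ elements, such that the polynomial $f(S)=\prod_{\sigma\in\Sigma}(S-\sigma)$ satisfies $v(f'(\sigma))\leq\epsilon$ for all $\sigma\in\Sigma$.
\end{lem}

\begin{proof} Let $m$ be the largest integer with $p^{n-m}\geq n/\epsilon$. Then $0\leq m<n$ and $p^m>\epsilon p^{n-1}/n$. Take $\Sigma=\{\zeta_{p^n}^j\mid0\leq j<p^m\}$. Fix $j$ in this range, and let $0\leq s<m$. There are $p^{m-s}-p^{m-s-1}$ values $j'$ in the range with $v(j'-j)=s$. For each of them,
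\[
v\big(\zeta_{p^n}^j-\zeta_{p^n}^{j'}\big)=\frac1{p^{n-s}-p^{n-s-1}}\ .
\]
Summing over $s$, we find $v(f'(\zeta_{p^n}^j))=mp^{m-n}\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Local}] Let $\tilde B=\bigoplus_{b\in J_n}T^bB_n^\circ$, and consider the $\Gamma$-module
\[
\tilde M=(\Lambda\otimes\tilde B/p)^G=\bigoplus_{b\in J_n}T^bM_n\ .
\]
Let $u:\tilde M\to M\to M'$ be the natural map. By Corollary \ref{Decomposition}, multiplication by $p^\epsilon$ on $M$ factors equivariantly through $\tilde M\to M$. By Proposition \ref{Perfectoid} (i), the cokernel of $H^i(\Gamma,M)\to H^i(V_\et,\LL\otimes\OO_V^+/p)$ is killed by $p^\epsilon$. Hence the quantity to be bounded is at most
\[
h=\rk_{(d+3)\epsilon}\big(H^i(\Gamma,\tilde M)\to H^i(\Gamma,M')\big)\ .
\]

Let $R=\OO[\gamma_1,\ldots,\gamma_d]$ be the polynomial ring. For $\chi\in\mu_{p^n}^d$, let $\OO_\chi=R/(\gamma_1-\chi_1,\ldots,\gamma_d-\chi_d)$. The groups $\Ext^i_R(\OO_\chi,-)$ are computed by the Koszul complex of the operators $\gamma_j-\chi_j$. For $\chi=1$, and discrete $\Gamma$-modules killed by $p$, this complex computes continuous $\Gamma$-cohomology.

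Given $\chi$, choose $b\in p^{-n}\Z^d$ with $\gamma_jT^b=\chi_jT^b$ for all $j$. Multiplication by $T^b$ is an automorphism of the $\OO$-modules $\tilde M$ and $M'$. It commutes with $u$, and satisfies
\[
(\gamma_j-\chi_j)\circ T^b=\chi_j\,T^b\circ(\gamma_j-1)\ .
\]
So it identifies the Koszul complexes for $1$ and for $\chi$, after rescaling their terms by units. In particular,
\begin{equation}\label{Twists}
\rk_{(d+3)\epsilon}\big(\Ext^i_R(\OO_\chi,u)\big)=h\qquad\text{for all }\chi\in\mu_{p^n}^d\ .
\end{equation}

Take $\Sigma$ and $f$ from Lemma \ref{Characters}, and let $Q=R/(f(\gamma_1),\ldots,f(\gamma_d))$. For $\chi\in\Sigma^d$, the interpolation polynomial
\[
p^{d\epsilon}\prod_{j=1}^d\frac{f(\gamma_j)}{f'(\chi_j)(\gamma_j-\chi_j)}
\]
lies in $R$, and defines an $R$-linear map $\OO_\chi\to Q$. Together with the natural projections, these give maps
\[
\bigoplus_{\chi\in\Sigma^d}\OO_\chi\to Q\to\bigoplus_{\chi\in\Sigma^d}\OO_\chi
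\]
with composite $p^{d\epsilon}$. Therefore $p^{d\epsilon}\bigoplus_\chi\Ext^i_R(\OO_\chi,u)$ factors through $\Ext^i_R(Q,u)$. By \eqref{Twists}, this gives
\begin{equation}\label{Lower}
|\Sigma|^d\,h\leq\rk_{3\epsilon}\big(\Ext^i_R(Q,u)\big)\ .
\end{equation}

It remains to bound the right-hand side. The groups $\Ext^i_R(Q,-)$ are computed by the Koszul complex of the regular sequence $f(\gamma_1),\ldots,f(\gamma_d)$, so they commute with direct sums. Write $\tilde M=\tilde M_1\oplus\tilde M_2$, where $\tilde M_1$ is the sum of the $p^{ed}$ summands $T^bM_n$ with $b\in p^{-n-e}\Z^d$, and $\tilde M_2$ is the sum of the others.

On each summand of $\tilde M_2$, some $\gamma_j^{p^n}$ acts as multiplication by a root of unity $\zeta$ of $p$-power order greater than $p^e$. On the other hand, $\gamma_j^{p^n}-1$ kills $Q$, because $f$ divides $S^{p^n}-1$. So $\zeta-1$ kills the $\Ext$ groups of this summand. As $v(\zeta-1)\leq p^{-e}\leq\epsilon$, we see that $p^\epsilon$ kills $\Ext^i_R(Q,\tilde M_2)$.

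It follows that $p^{3\epsilon}$ times the image of $\Ext^i_R(Q,u)$ is a subquotient of a direct sum of $\binom di$ copies of $p^{3\epsilon}u(\tilde M_1)$. Now $u(\tilde M_1)$ is a sum of $p^{ed}$ modules $T^bu(M_n)$, so Lemma \ref{Sections} gives
\[
\rk_{3\epsilon}\big(\Ext^i_R(Q,u)\big)\leq2^dp^{ed}c_0\,r\,p^{nd}\ .
\]
Combining this with \eqref{Lower} and $|\Sigma|\geq\epsilon p^{n-1}/n$, we obtain
\[
h\leq c_0\Big(\frac{2p^{e+1}}\epsilon\Big)^d\,r\,n^d\ .
\]
Since $n=N_0+e+2\ell(G)$, this proves the theorem.
\end{proof}

\section{Bounds for \'etale cohomology}\label{SecGlobal}

\begin{proof}[Proof of Theorem \ref{ThmB}] We show at the same time that $H^i(X_\et,\LL)=0$ for $i>2d$.

First, let $X$ be smooth. We may assume that it is connected and that $d\geq1$. The vanishing is part of Theorem \ref{Primitive}, so we fix $i\leq2d$. Put
\[
H=H^i(X_\et,\LL\otimes\OO_X^+/p)\ ,\qquad s=i+1\ ,\qquad\delta=\frac1{2s}\ .
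\]
Choose coverings $(V_\alpha^{(k)})_\alpha$, for $k=0,\ldots,s$, as in Proposition \ref{Covers}. They do not depend on $\LL$. Each of them gives a spectral sequence
\[
E^{a,b}_{1,(k)}=\bigoplus_{|J|=a+1}H^b\big(V^{(k)}_{J,\et},\LL\otimes\OO_X^+/p\big)\Rightarrow H^{a+b}(X_\et,\LL\otimes\OO_X^+/p)\ ,
\]
and hence a filtration on $H$ with $s$ steps. Restriction maps the $k$-th spectral sequence to the $(k+1)$-st, and induces the identity on $H$. By Theorem \ref{Local}, the maps on $E_1^{a,b}$ have $\rk_\delta$ at most $c_1r(1+\ell(G))^d$, where $c_1$ depends only on the coverings and on $\delta$. The same bound holds on the subquotients $E_\infty^{a,b}$. Now Lemma \ref{Filtered} gives
\[
\rk(p^{1/2}H)\leq s\,c_1\,r\,(1+\ell(G))^d\ .
\]
Let $h=\dim_\F H^i(X_\et,\LL)$. By Theorem \ref{Primitive}, there is a map $(\OO/p)^h\to H$ whose kernel is killed by $p^{1/4}$. Lemma \ref{Kernel} shows that
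\[
h=\rk\big(p^{3/4}(\OO/p)^h\big)\leq\rk(p^{1/2}H)\ .
\]
This settles the smooth case.

In general, we use induction on $d$. Passing to the reduced subspace does not change the \'etale site, so we may assume that $X$ is reduced. If $d=0$, then $X$ is smooth. Otherwise, take $X'$, $Z$ and $E$ from Proposition \ref{Resolution}. Then
\[
\dim H^i(X_\et,\LL)\leq\dim H^i(X'_\et,\LL)+\dim H^i(Z_\et,\LL)+\dim H^{i-1}(E_\et,\LL)\ .
\]
The pullbacks of $\LL$ are associated with the same $G$ and $\Lambda$. So both assertions follow from the smooth case for $X'$, and the inductive hypothesis for $Z$ and $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}] Apply Theorem \ref{ThmB} to the torsor of bases of $\LL$, with $G=\GL_r(\F)$ and $\Lambda=\F^r$. A Sylow $p$-subgroup of $G$ is $1+\mathfrak n$, where $\mathfrak n$ is the algebra of strictly upper triangular matrices. The subgroups $1+\mathfrak n^{2^j}$ form a series whose quotients are the additive groups $\mathfrak n^{2^j}/\mathfrak n^{2^{j+1}}$. As $\mathfrak n^r=0$, we get $\ell(G)\leq\lceil\log_2r\rceil$.
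\end{proof}

\begin{rem}\label{Obstacle} Growth of order $r\log r$ does occur locally. Let $m\geq2$ be prime to $p$, and let $n\geq2m$. The equation $y^{p^n}=1+x^m$ defines an \'etale cover of degree $r=p^n$ of the disc $v(x)\geq1$. Consider the disc $v(x^m)\geq n+\frac1{p-1}$, which lies in the fixed disc $v(x)\geq2$. On it, $1+x^m$ has a $p^{n-1}$-th root, and the cover breaks up into $p^{n-1}$ affinoids. Each of these reduces to an Artin--Schreier curve $z^p-z=t^m$, of genus $(p-1)(m-1)/2$. For $m$ close to $n/2$, the total genus is of order $r\log r$.

This suggests that the dependence on $\ell(G)$ cannot be removed from Theorem \ref{Local}, so that a linear bound on a proper variety would need a further global input. We do not prove this, and the example says nothing about the sharpness of Theorem \ref{ThmA}.
\end{rem}

\section{Applications}\label{SecAppl}

\begin{proof}[Proof of Corollary \ref{CorC}] (i) The group $H^i(X_\et,\LL)$ is the inverse limit of the finite groups $H^i(X_\et,\LL/p^n)$. So it is a profinite $\Z_p$-module, and $H^i(X_\et,\LL)/p$ injects into $H^i(X_\et,\LL/p)$. Now apply Theorem \ref{ThmA} and the topological Nakayama lemma.

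(ii) Let $K$ be the completed algebraic closure of $k$, and let $\LL$ be the given sheaf, which we may assume to be torsion-free. By \cite[Theorem 8.4]{Scholze},
\[
H^i(X_{K,\et},\LL)\otimes_{\Z_p}K\cong\bigoplus_jH^{i-j,j}_{\mathrm{Hodge}}(X,\mathcal{E})\otimes_kK(-j)\ .
\]
So the claim follows from (i).

(iii) The second inequality is Theorem \ref{ThmA} for the direct image of $\F_p$ along $Y\to X$. The Hodge--Tate spectral sequence of a proper smooth rigid-analytic variety over $K$ degenerates, by \cite[Theorem 13.3]{BMS}. So the sum of the Hodge numbers of $Y$ is $\sum_i\dim H^i(Y_\et,\Q_p)$. By the proof of (i), this is at most $\sum_i\dim H^i(Y_\et,\F_p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorD}] Let $I^\bullet$ be a minimal injective resolution of $R\Gamma(Y_\et,\F_p)$ over $\F_p[G]$, and put $k=\lceil c(1+\ell(G))^d\rceil$. Let $\Lambda$ be a simple $\F_p[G]$-module, with associated local system $\LL$. By minimality, $\Hom_G(\Lambda,I^\bullet)$ has zero differentials. By the Hochschild--Serre isomorphism, we get
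\[
\Hom_G(\Lambda,I^i)=H^i(X_\et,\LL^\vee)\ .
\]
This vanishes unless $0\leq i\leq2d$. By Theorem \ref{ThmB}, its dimension is at most $k\dim\Lambda=\dim\Hom_G(\Lambda,\F_p[G]^k)$. Hence $I^i=0$ outside the stated range, and the socle of $I^i$ embeds into $\F_p[G]^k$. As $I^i$ is the injective hull of its socle and $\F_p[G]$ is self-injective, $I^i$ is a direct summand of $\F_p[G]^k$.
\end{proof}

\section{Miscellany}\label{SecMisc}

Here we state the results from the literature in the form in which they were used. An almost isomorphism is a map whose kernel and cokernel are killed by $p^\epsilon$ for every $\epsilon>0$.

\begin{thm}\label{Primitive} Let $X/K$ be proper and smooth, and let $\LL$ be an $\F$-local system on $X$. The groups $H^i(X_\et,\LL)$ are finite, they are zero for $i>2\dim X$, and the natural map
\[
H^i(X_\et,\LL)\otimes\OO/p\to H^i(X_\et,\LL\otimes\OO_X^+/p)
\]
is an almost isomorphism.
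\end{thm}

\begin{proof} With tensor products over $\F_p$, this is \cite[Theorem 5.1]{Scholze}. That map is linear over $\F\otimes_{\F_p}\OO/p$, which is a product of copies of $\OO/p$. We take the factor belonging to the chosen map $\F\to\OO/p$.
\end{proof}

\begin{prop}\label{Covers} Let $X/K$ be proper, smooth and connected, and let $s\geq1$. There are affinoid open coverings $(V_\alpha^{(k)})_\alpha$ of $X$, for $k=0,\ldots,s$, with a common finite index set and the following property. For every nonempty set $J$ of indices, $V_J^{(k)}=\bigcap_{\alpha\in J}V_\alpha^{(k)}$ admits the structure of a chart, and $V_J^{(k+1)}\Subset V_J^{(k)}$ for $k<s$.
\end{prop}

\begin{proof} Take the coverings of \cite[Lemma 5.3]{Scholze}. Then $V_J^{(k)}$ is a chart, and $V_J^{(k+1)}$ is a rational subset of it whose closure in $X$ lies in $V_J^{(k)}$. As $X$ is proper, this makes the restriction map completely continuous, cf. the proofs of \cite[Lemmas 5.6 and 5.8]{Scholze}.
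\end{proof}

\begin{prop}\label{Perfectoid} Let $V$, $Y$, $G$, $\Lambda$, $\LL$ and $M$ be as in Section \ref{SecLocal}.
\begin{enumerate}
\item There are almost isomorphisms $H^i(\Gamma,M)\to H^i(V_\et,\LL\otimes\OO_V^+/p)$, compatible with restriction to rational subsets of $V$.
\item For every $\epsilon>0$, there are finitely many $x_a,y_a\in B_\infty^\circ$ such that, modulo $p$, the sum $\sum_ax_a\,g(y_a)$ equals $p^\epsilon$ for $g=1$, and equals $0$ for all other $g\in G$.
\end{enumerate}
\end{prop}

\begin{proof} The toric towers $V_\infty$ and $Y_\infty$ over $V$ and $Y$ are affinoid perfectoid, and the completion of $B_\infty$ is a $G$-Galois extension of the completion of $\bigcup A_n$, by \cite[Lemma 4.5]{Scholze}. The sheaf $\LL\otimes\OO_V^+/p$ is a direct summand of $\LL\otimes_{\F_p}\OO_V^+/p$. By \cite[Lemmas 4.10 and 4.12]{Scholze}, its higher cohomology on $V_\infty$ is almost zero, and $M$ maps almost isomorphically to its sections on $V_\infty$. The Cartan--Leray spectral sequence gives (i), as in the proof of \cite[Lemma 5.6 (i)]{Scholze}.

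By the almost purity theorem, \cite[Theorem 7.9]{Perfectoid}, $p^\epsilon$ times the diagonal idempotent of the above Galois extension has the form $\sum_ax_a\otimes y_a$, with $x_a$ and $y_a$ in the $p$-adic completion of $B_\infty^\circ$. Approximating these elements modulo $p$ gives (ii).
\end{proof}

\begin{prop}\label{Shilov} Let $A$ be a smooth affinoid $K$-algebra. Each generic point of $\Spec\tilde A$ is the specialization of a unique rank $1$ point, called a Shilov point. The supremum norm of $A$ is the maximum of the absolute values at the Shilov points, and each of these has value group $|K^\times|$.
\end{prop}

\begin{proof} See \cite[Proposition 2.4.4]{Berkovich}. The assertion about value groups follows from Abhyankar's inequality, as $K$ is algebraically closed.
\end{proof}

\begin{prop}\label{Resolution} Let $X/K$ be proper and reduced of dimension $d\geq1$, with singular locus $Z$. There is a proper map $f:X'\to X$, with $X'$ smooth of dimension $d$, such that $Z$ and $E=f^{-1}(Z)$ have dimension less than $d$, and such that for every $\F$-local system $\LL$ there is a long exact sequence
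\[
\ldots\to H^{i-1}(E_\et,\LL)\to H^i(X_\et,\LL)\to H^i(X'_\et,\LL)\oplus H^i(Z_\et,\LL)\to\ldots\ .
\]
\end{prop}

\begin{proof} By \cite[Theorem 5.2.2]{Temkin}, there is a resolution $f$ which is an isomorphism over $X\setminus Z$, and for which $E$ is nowhere dense. Let $j:Z\to X$ and $g:E\to X$ be the natural maps. The sequence comes from the exact triangle
\[
\LL\to Rf_\ast f^\ast\LL\oplus j_\ast j^\ast\LL\to Rg_\ast g^\ast\LL\ .
\]
Its exactness can be checked on stalks. Outside $Z$, it is clear. At a geometric point of $Z$, the stalks of $Rf_\ast f^\ast\LL$ and $Rg_\ast g^\ast\LL$ are the cohomology of one and the same fibre, by \cite[Proposition 2.6.1]{Huber}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHLS} P.~Achinger, K.~H\"ubner, M.~Lara, and J.~Stix. Tame fundamental groups of rigid spaces. arXiv:2608.12601.

\bibitem{Berkovich} V.~Berkovich. {\em Spectral theory and analytic geometry over non-Archimedean fields}. Mathematical Surveys and Monographs 33. Amer. Math. Soc., 1990.

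\bibitem{BH} B.~Bhatt and D.~Hansen. The six functors for Zariski-constructible sheaves in rigid geometry. {\em Compos. Math.}, 158:437--482, 2022.

\bibitem{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze. Integral $p$-adic Hodge theory. {\em Publ. Math. IH\'ES}, 128:219--397, 2018.

\bibitem{DR} B.~Dwork and P.~Robba. On natural radii of $p$-adic convergence. {\em Trans. Amer. Math. Soc.}, 256:199--213, 1979.

\bibitem{Faltings} G.~Faltings. Almost \'etale extensions. {\em Ast\'erisque}, 279:185--270, 2002.

\bibitem{HT} H.~Hu and J.-B.~Teyssier. Estimates for Betti numbers and relative Hermite--Minkowski theorem for perverse sheaves. arXiv:2502.11060.

\bibitem{Huber} R.~Huber. {\em \'Etale cohomology of rigid analytic varieties and adic spaces}. Aspects of Mathematics E30. Vieweg, 1996.

\bibitem{KL} K.~Kedlaya and R.~Liu. Finiteness of cohomology of local systems on rigid analytic spaces. arXiv:1611.06930.

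\bibitem{Kiehl} R.~Kiehl. Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie. {\em Invent. Math.}, 2:191--214, 1967.

\bibitem{LNRZ} S.~Li, W.~Nizio\l, E.~Reinecke, and B.~Zavyalov. Poincar\'e duality for pro-\'etale $\Q_p$-local systems. arXiv:2609.12110.

\bibitem{Lut} W.~L\"utkebohmert. Riemann's existence problem for a $p$-adic field. {\em Invent. Math.}, 111:309--330, 1993.

\bibitem{Perfectoid} P.~Scholze. Perfectoid spaces. {\em Publ. Math. IH\'ES}, 116:245--313, 2012.

\bibitem{Scholze} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. {\em Forum Math. Pi}, 1:e1, 2013. Corrigendum, 4:e6, 2016. arXiv:1205.3463.

\bibitem{Survey} P.~Scholze. Perfectoid spaces: a survey. In {\em Current developments in mathematics 2012}, pages 193--227. International Press, 2013.

\bibitem{Tate} J.~Tate. $p$-divisible groups. In {\em Proc. Conf. Local Fields (Driebergen, 1966)}, pages 158--183. Springer, 1967.

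\bibitem{Temkin} M.~Temkin. Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case. {\em Duke Math. J.}, 161:2207--2254, 2012.

\end{thebibliography}

\end{document}
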